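# Topological concordance of two-bridge knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the subgroup of the topological knot concordance group generated by two-bridge knots, and show that it coincides with its smooth counterpart. Each class in it contains a unique reduced sum $K$ of two-bridge knots, and $H_1(\Sigma(K))$ embeds in $H_1(\Sigma(J))$ for every knot $J$ in the class. In addition, we determine which connected sums of lens spaces embed topologically in $S^4$. The main tool is a splitting theorem for Casson–Gordon characters of any odd order, proved by counting flat $SU(2)$ connections on topological 4-manifolds. We conclude with some examples.

## 1 Introduction

Let $K$ be a knot in $S^3$ and $\Sigma(K)$ its double branched cover. In [Gr], Grigsby studies the knot Floer homology of the lift of $K$ to $\Sigma(K)$, chiefly for two-bridge knots. She relates it to the torsions that accompany the Casson–Gordon invariants, and suggests looking there for new slice obstructions.

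Obstructions of two kinds meet in this suggestion. Those coming from Floer homology [GRS] are smooth, while those of Casson and Gordon [CG] apply to locally flat disks. We ask whether the two categories differ on two-bridge knots.

**Definition 1.1.** $\mathcal B^{\rm diff}$ and $\mathcal B^{\rm top}$ are the subgroups generated by two-bridge knots in the smooth and topological concordance groups.

Lisca [L1, L2] computed $\mathcal B^{\rm diff}$ using Donaldson's theorem. Work on $\mathcal B^{\rm top}$, such as [CG, LN, Mi], uses characters of prime power order and treats particular families; see [AL] for the general question. The smooth and topological four-genera of a two-bridge knot can differ [FM]. Nevertheless, we have the following, stated in full in Section 4.

**Theorem 4.2.** *The natural map $\mathcal B^{\rm diff}\to\mathcal B^{\rm top}$ is an isomorphism. A connected sum of two-bridge knots is topologically slice if and only if it is ribbon.*

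The full statement gives a basis for $\mathcal B^{\rm top}$ and the topological concordance order of every two-bridge knot. It also constrains *arbitrary* knots topologically concordant to sums of two-bridge knots, extending a smooth theorem of Aceto, Celoria and Park [ACP]. One consequence is that, on these sums, the Floer-theoretic obstructions of [GRS] obstruct topological concordance.

We also settle the corresponding embedding problem. Gilmer and Livingston [GL] treated two summands of prime power order, and Donald [Do] treated the smooth case.

**Theorem 4.8.** *A connected sum of lens spaces embeds locally flatly in $S^4$ if and only if it has the form $Y\#-Y$, with $Y$ a connected sum of lens spaces of odd order.*

Both results rest on an obstruction that is not special to lens spaces. Under a nondegeneracy hypothesis, the characters that extend over a homology cobordism can tie the boundary components together only in pairs (Theorem 3.2).

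Section 2 fixes conventions and recalls the signatures of lens spaces.

Section 3 builds a finite-dimensional model for flat connections on a topological 4-manifold and proves the splitting theorem.

Section 4 applies it to two-bridge knots and lens spaces, and ends with examples.

## 2 Background and conventions

Unless stated otherwise, 3- and 4-manifolds are compact, oriented and topological, and embeddings are locally flat.

### 2.1 Characters and signatures

If $H_1(X)$ is finite, put $\hat H(X)=\operatorname{Hom}(H_1(X),\mathbb Q/\mathbb Z)$. A character $\chi\in\hat H(X)$ defines a flat Hermitian line bundle $\mathbb C_\chi$. A character of a rational homology 3-sphere $Y$ is *nondegenerate* if $H^1(Y;\mathbb C_\chi)=0$. All characters of a lens space are nondegenerate.

**Definition 2.1.** A *mod 2 punctured sphere* is a connected 4-manifold $W$ with $H_1(W;\mathbb Z_2)=H_2(W;\mathbb Z_2)=0$ whose boundary is a disjoint union of $\mathbb Z_2$-homology spheres $Y_1,\dots,Y_N$, with $N\ge1$.

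For such a $W$, the group $H_1(W)$ has odd order, $b_2(W)=0$, and the Euler characteristic is $2-N$. Write $\hat H_i=\hat H(Y_i)$, and let $M=M(W)\subset\bigoplus\hat H_i$ be the image of $\hat H(W)$. We use three standard facts.

- $M=M^\perp$ with respect to the linking form. Hence the projection of $M$ to any partial sum $\hat H'$ of the $\hat H_i$ is the annihilator of $M\cap\hat H'$ in $\hat H'$.

- If $\tilde\chi\in\hat H(W)$ restricts to $\chi=(\chi_i)$, then the signature of $H^2(W;\mathbb C_{\tilde\chi})$ is
$$\sigma(\chi):=\sum_i\sigma(Y_i,\chi_i),$$
where $\sigma(Y_i,\chi_i)$ is the Casson–Gordon invariant [CG]. For topological $W$ this follows from the topological $G$-signature theorem [Wa, §14B].

- Let $\mathcal V$ be a flat orthogonal or unitary bundle on $W$ with $H^1(\partial W;\mathcal V)=0$, and put $h^j=\dim H^j(W;\mathcal V)$. Then $H^2(W,\partial W;\mathcal V)=H^2(W;\mathcal V)$, and its intersection form is nondegenerate. Duality, the sequence of the pair and the Euler characteristic give
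$$\begin{aligned}h^3&=\dim H^1(W,\partial W;\mathcal V)=h^1+h^0(\partial W)-h^0,\\ h^2-2h^3&=(2-N)\operatorname{rk}\mathcal V-h^0(\partial W).\end{aligned}\tag{1}$$

### 2.2 Lens spaces and lattice points

Let $p$ be odd. Up to an overall sign, and for a suitable generator $\chi$ of $\hat H(L(p,q))$, the invariant $\sigma(L(p,q),r\chi)$ equals
$$\sigma(r)=-\frac2p\sum_{s=1}^{p-1}\cot\frac{\pi s}{p}\,\cot\frac{\pi qs}{p}\,\sin^2\frac{\pi qrs}{p};$$
see [APS, §2] and [CG].

**Theorem 2.2** (Atiyah–Bott and Milnor [AB, §7]). *If $L,L'$ are lens spaces of odd order and some isomorphism $\hat H(L)\to\hat H(L')$ preserves $\sigma$, then $L\cong L'$ as oriented manifolds.*

Let $((x))=x-\lfloor x\rfloor-\frac12$ for $x\notin\mathbb Z$, and $((x))=0$ for $x\in\mathbb Z$. The expansion $((k/p))=-\frac1{2p}\sum_s\cot(\pi s/p)\sin(2\pi ks/p)$ gives
$$\sigma(0)=0,\qquad \sigma(r+1)-\sigma(r)=2\Big(\Big(\frac{qr}{p}\Big)\Big)+2\Big(\Big(\frac{q(r+1)}{p}\Big)\Big).\tag{2}$$

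Let $qq'\equiv1\pmod p$, and put
$$\Lambda=\{(x,y)\in\mathbb Z^2: y\equiv qx \bmod p\},\qquad \Phi(x,y)=\tfrac14\sigma(x-q'y).$$
For a box $B=[x_0,x_1]\times[y_0,y_1]$ with integer vertices, let $\Lambda[B]$ count the points of $\Lambda$ in $B$, with weight $\frac12$ on edges and $\frac14$ at vertices.

**Lemma 2.3.** $\Lambda[B]-\operatorname{area}(B)/p=\Phi(x_1,y_1)-\Phi(x_0,y_1)-\Phi(x_1,y_0)+\Phi(x_0,y_0)$.

*Proof.* Both sides are additive, so we may take $B$ to be a unit square. The difference $((\frac{t-1}p))-((\frac tp))$ equals $\frac12-\frac1p$ if $t\equiv0$ or $1\pmod p$, and $-\frac1p$ otherwise. Apply (2), with $t=qx_0-y_0$ and $t=qx_1-y_0$. ∎

### 2.3 Example: four trefoils

The double cover of the trefoil is $L(3,1)$, and (2) gives $\sigma(\pm1)=-\frac13$. For four copies, the vectors $(1,1,1,0)$ and $(0,1,-1,1)$ span a subgroup $M=M^\perp$ of $\mathbb Z_3^4$. Each of its nonzero elements has three nonzero coordinates and total signature $-1$. The next section rules out this subgroup on the basis of its supports alone.

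## 3 Flat connections and $\sigma(Y,\chi)$

Throughout this section $W$ is a mod 2 punctured sphere. The *support* of $\chi\in M$ is $\{i:\chi_i\ne0\}$. A nonzero $\chi\in M$ is *indecomposable* if it is not a sum of two nonzero elements of $M$ with disjoint supports. We first state the two results of the section.

**Theorem 3.1.** *Let $\chi\in M$ be indecomposable, with support of size $k$, and suppose each $\chi_i$ is nondegenerate. Then either $k=1$ and $\sigma(\chi)=\pm1$, or $k=2$ and $\sigma(\chi)=0$.*

Put $M_i=M\cap\hat H_i$, and let $M_i^\perp\supset M_i$ be its annihilator in $\hat H_i$.

**Theorem 3.2.** *Suppose all characters of all the $Y_i$ are nondegenerate. Then $\{1,\dots,N\}$ has a partition into blocks of size one or two such that $M$ is the direct sum of its subgroups supported on the blocks. Moreover:*

(a) *$\sigma(Y_i,a)=\pm1$ for $a\in M_i\setminus0$.*

(b) *If $(a,b)\in M$ is supported on a block $\{i,j\}$ and $a\notin M_i$, then $\sigma(Y_i,a)+\sigma(Y_j,b)=0$.*

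(c) *$\sigma(Y_i,\cdot)$ is constant on $a+M_i$ for each $a\in M_i^\perp\setminus M_i$.*

On a smooth 4-manifold, flat connections are the anti-self-dual connections of zero energy, so they are cut out by half of the flatness equations. We will find such a half using only Poincaré duality, and then count the reducible solutions.

### 3.1 Simplicial connections

Fix $\chi$ as in Theorem 3.1. Let $G=SU(2)$, with Lie algebra $\mathfrak g$. Since $\hat H_i$ has odd order, we can form the $G$-representation
$$\theta_i=\mathbb C_{\chi_i/2}\oplus\mathbb C_{-\chi_i/2}$$
of $\pi_1(Y_i)$. Its adjoint is $\mathbb R\oplus\mathbb C_{\chi_i}$, so $H^1(Y_i;\operatorname{ad}\theta_i)=0$.

A compact manifold has the homotopy type of a finite complex [We]. We may therefore choose a finite simplicial pair $(X,\partial X)\simeq(W,\partial W)$. Order its vertex set $X^0$, and choose a relative 4-cycle $z$ representing the fundamental class.

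A *connection* $A$ assigns $A_{ij}\in G$ to each oriented edge, with $A_{ji}=A_{ij}^{-1}$. It is *flat* if $A_{ij}A_{jk}A_{ki}=1$ on every triangle. The compact group $\mathcal G=G^{X^0}$ acts by $A_{ij}\mapsto g_iA_{ij}g_j^{-1}$. We use the following notation.

- $\mathcal P$ is the set of connections that are flat on $\partial X$, with holonomies conjugate to the $\theta_i$. Their restrictions to $\partial X$ form one orbit, so $\mathcal P$ is a closed smooth manifold.
- $\mathcal R\subset\mathcal P$ is the compact set of flat connections.
- $C^j=C^j(X,\partial X;\mathfrak g)$. The value of a cochain on a simplex is placed at its first vertex, so $\mathcal G$ acts orthogonally on $C^j$.

For $A\in\mathcal P$ near $\mathcal R$, define $s(A)\in C^2$ by
$$s(A)_{ijk}=\log(A_{ij}A_{jk}A_{ki}),\qquad i<j<k.$$
For $c\in C^2$, numbering the vertices of each simplex in order, put
$$(d_Ac)_{0123}=\operatorname{Ad}(A_{01})c_{123}-c_{023}+c_{013}-c_{012},$$
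$$Q_A(c)=\sum z_{01234}\,\langle c_{012},\operatorname{Ad}(A_{02})c_{234}\rangle.$$
All three constructions are smooth in $A$ and equivariant. When $A$ is flat, $d_A$ is the twisted coboundary and $Q_A$ is the cup square evaluated on $z$.

### 3.2 Limits of curvature are isotropic

**Lemma 3.3.** *Suppose $A_n\in\mathcal P\setminus\mathcal R$ converge to $A\in\mathcal R$, and $s(A_n)/|s(A_n)|\to c$. Then $d_Ac=0$ and $Q_A(c)=0$.*

*Proof of Lemma 3.3.* We pass to differential forms. View $G$ as the unit quaternions, and set $A_{ii}=1$. For a connection $A'$ and a point $t\in X$ with barycentric coordinates $t_i$, consider the Hermitian quaternionic matrix
$$\Pi_{A'}(t)=\Big(t_it_jA'_{ij}\Big/\sum\nolimits_k t_k^2\Big)_{i,j\in X^0}.$$
If $A'$ is flat on a simplex, write $A'_{ij}=h_ih_j^{-1}$ there. Then $\Pi_{A'}(t)$ is the orthogonal projection onto the line through the unit vector $v(t)=(t_ih_i)_i/|t|$.

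Hence, for $A'$ near $\mathcal R$, the top eigenlines of $\Pi_{A'}$ form a quaternionic line bundle over $X$. It is smooth on each simplex and depends smoothly on $A'$. Orthogonal projection gives it a connection, with curvature $F_{A'}$. Since $v^*dv=0$, this curvature vanishes on every simplex where $A'$ is flat, and parallel transport along the edges is given by the $A'_{ij}$.

By Stokes' theorem, the derivative of $\int_z\langle F_{A'}\wedge F_{A'}\rangle$ along a path in $\mathcal P$ is an integral over $\partial z$ whose integrand has $F_{A'}$ as a factor. That factor vanishes on $\partial X$. Joining $A_n$ to $A$ by a short path, we get
$$\int_z\langle F_{A_n}\wedge F_{A_n}\rangle=0\qquad\text{for large } n.\tag{3}$$

Put $\epsilon_n=|s(A_n)|$. On a simplex with first vertex $0$, apply the gauge transformation $g_i=(A_n)_{0i}$; these transformations converge as $n\to\infty$. The edges $0i$ now carry $1$, and the other edges $ij$ carry $\exp s(A_n)_{0ij}$. In this gauge the curvature is a smooth function of the $s(A_n)_{0ij}$, vanishing when they all vanish.

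Thus $F_{A_n}/\epsilon_n$ converges smoothly on each simplex to a piecewise smooth 2-form $\omega$. It has values in the flat bundle $\operatorname{ad}A$ and vanishes on $\partial X$. The Bianchi identity shows that $\omega$ is closed, and (3) gives $\int_z\langle\omega\wedge\omega\rangle=0$.

Up to a universal sign, the logarithm of the holonomy around a triangle is the integral of $F_{A_n}$ over it plus $O(\epsilon_n^2)$. So integration sends $\omega$ to $\pm c$. Integration is a chain map and respects products in cohomology, by the simplicial de Rham theorem. Both claims follow. ∎

### 3.3 Half of the flatness equations

For $A\in\mathcal R$, let $B_A\subset Z_A\subset C^2$ be the coboundaries and cocycles. Split $Z_A=B_A\oplus H_A^+\oplus H_A^-$, invariantly under the stabilizer of $A$, with $\pm Q_A$ positive definite on $H_A^\pm$.

**Lemma 3.4.** *There are an invariant neighborhood $\mathcal U$ of $\mathcal R$ in $\mathcal P$ and a smooth equivariant subbundle $E\subset\mathcal U\times C^2$, of locally constant rank, with the following properties.*

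1. *The orthogonal projection $s^+$ of $s$ to $E$ has zero set exactly $\mathcal R$.*
2. *For $A\in\mathcal R$, the projection $B_A\to E_A$ is injective, and its cokernel is isomorphic to $H_A^+$ as a representation of the stabilizer.*

*Proof of Lemma 3.4.* For $A\in\mathcal R$ put $\iota^\pm(A)=\dim H_A^\pm+\operatorname{codim}Z_A$. For $T>0$ consider the quadratic form
$$Q_{A,T}(c)=Q_A(c)-T|d_Ac|^2.$$
A subspace on which it is negative definite meets $Z_A$ in dimension at most $\dim H_A^-$. So its negative index is at most $\iota^-(A)$. Equality holds for large $T$, since the form is then negative definite on $H_A^-\oplus Z_A^\perp$.

It follows that $\iota^-$ is lower semicontinuous on $\mathcal R$. Replacing $Q_A$ by $-Q_A$ shows the same for $\iota^+$.

Since $H^0(W,\partial W;\operatorname{ad}A)=0$, we have $\dim B_A=\dim C^1-\dim C^0-h^3$. Therefore
$$\iota^++\iota^-=h^2+2(\dim C^2-h^2-\dim B_A)=\text{const}-(h^2-2h^3).$$
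This is constant on $\mathcal R$ by (1). Two lower semicontinuous integer-valued functions with constant sum are locally constant.

The sets on which $Q_{A,T}$ has negative index $\iota^-(A)$ are therefore open in $\mathcal R$. They increase with $T$ and cover $\mathcal R$, so one value of $T$ works everywhere. By compactness, the negative eigenvalues of $Q_{A,T}$ on $\mathcal R$ are then at most $-3\eta$ for some $\eta>0$.

On an invariant neighborhood $\mathcal U$ of $\mathcal R$, no eigenvalue lies in $[-2\eta,-\eta]$. Let $N_A$ be the sum of the eigenspaces below this interval, and let $E_A=N_A^\perp$.

If (1) in the statement failed on every smaller neighborhood, there would be $A_n\to A\in\mathcal R$ with $0\neq s(A_n)\in N_{A_n}$. A subsequence of $s(A_n)/|s(A_n)|$ would converge to a unit vector $c\in N_A$. Then $Q_{A,T}(c)<0$, contradicting Lemma 3.3.

For the second property, $Q_{A,T}$ vanishes on $B_A$, so $B_A\cap N_A=0$. Also, $H_A^-\oplus Z_A^\perp$ is negative definite for $Q_{A,T'}$ when $T'\ge T$ is large, and so is $N_A$. Both are invariant maximal negative subspaces for that form, so they are isomorphic representations. Hence $E_A\cong B_A\oplus H_A^+$. ∎

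### 3.4 Proof of Theorem 3.1

Orient $W$ so that $\sigma(\chi)\le0$. Let $\tilde\chi$ be any extension of $\chi$ to $W$, and write $b^1,b^\pm$ for the complex dimensions of $H^1$ and $H^\pm$ with coefficients in $\mathbb C_{\tilde\chi}$. Here $h^0=0$ and $h^0(\partial W)=N-k$, so (1) gives $b^++b^--2b^1=2-k$. Hence the integer
$$\kappa:=b^1-b^+=\tfrac12\big(k-2+|\sigma(\chi)|\big)$$
does not depend on $\tilde\chi$. Since $k\ge1$, we have $\kappa\ge0$, and the theorem says that $\kappa=0$. Suppose that $\kappa\ge1$.

*The number of reducible orbits in $\mathcal R$ is odd.* A reducible connection has holonomy $\mathbb C_{\mu/2}\oplus\mathbb C_{-\mu/2}$, where $\mu\in\hat H(W)$ restricts to some $\chi'\in M$ with $\chi_i'=\pm\chi_i$ for each $i$. The elements $(\chi\pm\chi')/2$ of $M$ have disjoint supports and sum $\chi$. By indecomposability, $\chi'=\pm\chi$.

So the reducible orbits correspond to the extensions of $\chi$. These form a coset of a subgroup of $\hat H(W)$, which has odd order.

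*The number of reducible orbits is even.* The group $\bar{\mathcal G}=\mathcal G/\pm1$ acts freely at the irreducible points of $\mathcal R$. At a reducible point $A$ the stabilizer is a circle. Its only nonzero weights on the cochain groups are $\pm1$.

The space $T_A\mathcal P$ consists of the 1-cochains on $X$ that restrict to coboundaries on $\partial X$, and the derivative of $s$ is the twisted coboundary. Its image is $B_A$. Its kernel consists of all 1-cocycles, because $H^1(\partial W;\operatorname{ad}A)=0$. So the slice at $A$ is $H^1(W;\operatorname{ad}A)\oplus B_A$. Since $b_1(W)=b_2(W)=0$, we have
$$H^1(W;\operatorname{ad}A)\cong\mathbb C^{b^1},\qquad H_A^+\cong\mathbb C^{b^+},$$
both with weight one.

Trivialize $E$ equivariantly over a small ball in the slice. The derivative of $s^+$ at the origin is zero on $\mathbb C^{b^1}$. By Lemma 3.4 it is injective on $B_A$, with cokernel $\mathbb C^{b^+}$. Adding a complex linear surjection $\mathbb C^{b^1}\to\mathbb C^{b^+}$ gives an equivariant surjection $L$ onto $E_A$ with kernel $\mathbb C^\kappa$.

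Use a radial cutoff to make $s^+$ equal to $L$ near the origin, and extend the change over $\bar{\mathcal G}$. On the subspace fixed by the circle, $L$ equals the derivative of $s^+$ and is injective. So, if the ball is small, all new zeros have trivial stabilizer.

Do this at every reducible orbit. Then perturb the section equivariantly, with compact support in the free locus, so that it is transverse to zero. Keep only the components of $\mathcal U$ on which
$$\dim\mathcal P-\dim\mathcal G-\operatorname{rk}E=2\kappa-1;$$
they contain all the reducible orbits.

The zero set modulo $\bar{\mathcal G}$ is now compact, and near each reducible orbit it is the cone $\mathbb C^\kappa/S^1$. Removing these cones leaves a compact $(2\kappa-1)$-manifold. Its boundary has one copy of $\mathbb{CP}^{\kappa-1}$ for each reducible orbit.

The adjoint representation at one vertex defines an $\mathbb R^3$-bundle over this manifold. It restricts to $\mathbb R\oplus\mathcal O(\pm1)$ on each boundary component, so $w_2^{\kappa-1}$ evaluates to $1$ on each. It must evaluate to $0$ on the whole boundary. Hence the number of reducible orbits is even, a contradiction. ∎

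### 3.5 Proof of Theorem 3.2

Every element of $M$ is a sum of indecomposables with disjoint supports. By Theorem 3.1, each of these supports has size at most two. Call $i$ and $j$ *partners* if some indecomposable has support $\{i,j\}$.

Suppose $i$ had two partners $j$ and $l$, given by indecomposables $(a,b,0)$ and $(a',0,c)$. Then $a,a'\notin M_i$, $b\notin M_j$ and $c\notin M_l$. Since the groups have odd order, $a\pm a'\notin M_i$ for some choice of sign. The element $(a\pm a',b,\pm c)$ of $M$ then has support of size three, and no single coordinate can be split off. So it is indecomposable, which is impossible.

Thus each index has at most one partner, and this gives the blocks. The elements in (a) and (b) are indecomposable, so those statements follow from Theorem 3.1.

For (c), an element $a\in M_i^\perp\setminus M_i$ is the projection of some $(a,b)\in M$ supported on a block of size two. Apply (b) to $(a+\mu,b)$ for each $\mu\in M_i$. ∎

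### 3.6 Relationship to gauge theory

The count of cones on projective spaces follows Fintushel and Stern [FS1]. Smooth homology cobordisms of space forms and related manifolds were studied by such methods in [FS2, Ma, Ru].

Replacing an isotropic equation by its positive half is the idea behind the virtual classes of Borisov and Joyce [BJ]. The matrices $\Pi_A$ are a standard device for almost flat bundles; compare [CGM]. In our setting, Lemmas 3.3 and 3.4 take the place of the anti-self-duality equation, so no smooth structure is needed.

## 4 Concordance of two-bridge knots

Let $K(p,q)$, with $p>1$ odd, be the two-bridge knot with double branched cover $L(p,q)$. By Schubert's classification, it is invertible and is determined by this oriented lens space. In particular, replacing $q$ by $\pm q^{\pm1}$ modulo $p$ changes it at most by a mirror image.

**Definition 4.1.** A two-bridge knot is *reducible* if it or its mirror is $K(p,q)$, where $m>1$ and one of the following holds:

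- (R1) $p=m^2n$ and $q=mnk+1$, with $n\ge1$ and $\gcd(m,k)=1$;
- (R2) $p=m^2$ and $q=d(m\pm1)$, with $1<d<m$ and $d\mid 2m\mp1$;
- (R3) $p=m^2$ and $q=d(m\pm1)$, with $1<d<m$, $d$ odd and $d\mid m\pm1$.

A connected sum of two-bridge knots is *reduced* if no summand is reducible and no two summands are mirror images. The empty sum is allowed.

Knots of types (R2) and (R3) are ribbon [L1]. A knot of type (R1) is a four-plat whose braid is conjugate to $n$ half twists. One band move alongside these twists turns it into the split union of $T(2,\pm n)$ and an unknot; see [L2, §3]. Finally, $J\#-J$ is always ribbon. Induction on the determinant therefore gives, for every sum $K$ of two-bridge knots, a ribbon concordance from a reduced sum up to $K$.

**Theorem 4.2.** *Let $K$ be a reduced sum of two-bridge knots, and let $J$ be any knot topologically concordant to $K$. Then $H_1(\Sigma(K))$ is isomorphic to a subgroup of $H_1(\Sigma(J))$. Consequently:*

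1. *A connected sum of two-bridge knots is topologically slice if and only if it is ribbon, and $\mathcal B^{\rm diff}\cong\mathcal B^{\rm top}$.*
2. *$\mathcal B^{\rm top}$ is a direct sum of cyclic groups, one for each non-reducible two-bridge knot up to mirror image. The summand is $\mathbb Z_2$ if the knot is amphichiral, and $\mathbb Z$ otherwise.*
3. *A non-ribbon knot $K(p,q)$ has topological concordance order two if $q^2\equiv-1\pmod p$, and infinite order otherwise.*

The arithmetic input is the following proposition, proved in Sections 4.1 and 4.2.

**Proposition 4.3.** *Let $p=m^2n$ be odd, with $m>1$. Suppose that*

- *$\sigma(r)=\pm1$ for $r\in mn\mathbb Z\setminus p\mathbb Z$, and*
- *$\sigma(r+mn)=\sigma(r)$ for $r\in m\mathbb Z\setminus mn\mathbb Z$.*

*Then $K(p,q)$ is reducible.*

*Proof of Theorem 4.2.* First consider any mod 2 punctured sphere whose boundary components are lens spaces of non-reducible knots.

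If $M_i$ had order $m>1$, then $M_i\subset M_i^\perp$ would give $|\hat H_i|=m^2n$. Parts (a) and (c) of Theorem 3.2 would then be the hypotheses of Proposition 4.3, a contradiction. So every $M_i$ is zero, and $M$ projects onto every $\hat H_i$.

It follows that every block is a pair $\{i,j\}$, on which $M$ is the graph of an isomorphism $\hat H_i\to\hat H_j$. By Theorems 3.2(b) and 2.2, we have $Y_j\cong-Y_i$.

Now take the double cover of $S^3\times I$ branched along a concordance from $K$ to $J$. The concordance has a normal bundle [FQ, §9.3], and the cover is a $\mathbb Z_2$-homology cobordism. Attach 3-handles along the connected sum spheres of $\Sigma(K)=L_1\#\dots\#L_r$. This gives a mod 2 punctured sphere $W$ with boundary $L_1\sqcup\dots\sqcup L_r\sqcup-\Sigma(J)$. Put
$$\hat H'=\bigoplus_i\hat H(L_i),\qquad M_0=M(W)\cap\hat H'.$$

The characters of $\Sigma(J)$ may be degenerate, so we double along it. The manifold $W'=W\cup_{\Sigma(J)}-W$ is a mod 2 punctured sphere with boundary $\bigsqcup L_i\sqcup\bigsqcup-L_i$, and the first part of the proof applies to it. Since $K$ is reduced, no block consists of two of the original $L_i$. Hence $M(W')\cap\hat H'=0$.

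An element of $M_0$ extends over $W'$, by the trivial character on $-W$. So $M_0=0$. Therefore $M(W)$ injects into $\hat H(\Sigma(J))$ and projects onto $\hat H'$. A subquotient of a finite abelian group is isomorphic to a subgroup, which proves the main statement.

Taking $J$ to be the unknot shows that no nonempty reduced sum is topologically slice. This gives statements 1 and 2. For statement 3, recall that $K(p,q)$ is amphichiral exactly when $q^2\equiv-1\pmod p$. A reducible non-ribbon knot is concordant to a nontrivial $T(2,\pm n)$, so it has nonzero signature. ∎

### 4.1 Proposition 4.3 when $n>1$ or $q\equiv\pm1\pmod m$

Suppose first that $n>1$, so that $n\ge3$. We show that $q\equiv\pm1\pmod{mn}$.

Let $B_j=[0,mn]\times[jm,(j+1)m]$, where neither $j$ nor $j+1$ is divisible by $n$. The second hypothesis and Lemma 2.3 give $\Lambda[B_j]=1$.

The vertical sides of $B_j$ contain no points of $\Lambda$. The side at height $jm$ contains one point if $j$ lies in
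$$\mathcal J=\{qi:0<i<n\}\subset\mathbb Z_{mn},$$
and none otherwise. Since $\Lambda[B_j]$ is an integer, $j\in\mathcal J$ if and only if $j+1\in\mathcal J$.

The set $\mathcal J$ has $n-1$ elements, none divisible by $n$. It is therefore an interval $\{bn+1,\dots,bn+n-1\}$. The residue $q$ occurs at least $n-2$ times as a difference of its elements. As $mn\ge3n$, this forces $q\equiv\pm1\pmod{mn}$.

Now let $n\ge1$ and suppose $q\equiv\pm1\pmod{mn}$. After taking the mirror we may write $q=mnk+1$. Put $h=\gcd(m,k)$ and $B=[0,mn]^2$.

The points of $\Lambda$ in $B$ are the $(x,x)$ with $m\mid kx$, so $\Lambda[B]=nh-\frac12$. The function $\Phi$ is $0$ at two vertices of $B$ and $\pm\frac14$ at the other two. Lemma 2.3 gives $n(h-1)\le1$. Since $h$ is odd, $h=1$, and the knot has type (R1).

### 4.2 Proposition 4.3 in the remaining case

Now let $p=m^2$ and $q\not\equiv\pm1\pmod m$. What we need here is the lattice point statement conjectured by Casson and Gordon (see [EL]), so we include a proof. The notation below is local to this subsection. The hypothesis and conclusion are both invariant under $q\mapsto\pm q^{\pm1}$.

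Let $\alpha,\beta$ be the odd integers in $(-m,m)$ with $\alpha\equiv q$ and $\alpha\beta\equiv1\pmod m$. We may assume $\alpha>0$. Then $3\le\alpha,|\beta|\le m-2$, and
$$\alpha\beta=1\pm2\nu m,\qquad 2\le2\nu<\min(\alpha,|\beta|),$$
where the sign is that of $\beta$. Put
$$\Gamma=\{(x,y)\in\mathbb Z^2:y\equiv\alpha x\bmod m\},\qquad\psi(x,y)=(qx-y)/m\in\mathbb Z_m.$$
Thus $\psi\colon\Gamma\to\mathbb Z_m$ has kernel $\Lambda$. One coordinate of a point of $\Gamma$ is divisible by $m$ exactly when the other is. The lattice $\Gamma$ contains
$$e_1=(m,0),\quad e_2=(0,m),\quad V=(1,\alpha),\quad U=(\beta,1).$$
We have $\psi(e_1)=\alpha$, $\psi(e_2)=-1$ and $q\equiv\alpha+m\psi(V)\pmod{m^2}$.

Let $S=(0,m)^2$. For $c\in\mathbb Z_m$, let $I(c)$ be the number of points of $\Gamma\cap S$ with $\psi=c$. This is also the number of points of $\Lambda$ in $S+ce_2$. Call $c$ *empty* if $I(c)=0$ and *double* if $I(c)=2$.

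**Lemma 4.4.** *Put $c_t=\lfloor t\alpha/2\nu\rfloor$ for $0<t<2\nu$.*

- *If $\beta<0$, then $c_t$ is empty for odd $t$ and double for even $t$.*
- *If $\beta>0$, then $c_t$ is double for odd $t$ and empty for even $t$, and $0$ and $\alpha-1$ are empty.*

*In all other cases $I(c)=1$.*

*Proof of Lemma 4.4.* Summing (2) gives
$$\sigma(mr)\equiv1+2(qr+r+\lfloor qr/m\rfloor)\pmod 4,\qquad 0<r<m.$$
The hypothesis therefore says that $\sigma(mr)=(-1)^{[r]+[qr]}$, where $[\,\cdot\,]$ is the least nonnegative residue modulo $m$. Put $\epsilon(c)=4\Phi(0,cm)$. Then $\epsilon(0)=0$ and
$$\epsilon(c)=(-1)^{\lfloor\beta c/m\rfloor+\lfloor c/m\rfloor}\qquad(m\nmid c).$$

Let $f(c)=\frac14(\epsilon(c)-\epsilon(c-\alpha))$. Using $\alpha\beta\equiv1\pmod{2m}$, we find that $f(0)=-\frac14$ and $f(\alpha)=\frac14$. We also find that $f(c)=\frac12\epsilon(c)$ for $0<c<\alpha$, and $f(c)=0$ for $\alpha<c<m$.

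Lemma 2.3 gives
$$\Lambda[\bar S+ce_2]=1+f(c)-f(c+1).$$
The left side is $I(c)+\frac14$ for $c=-1,0,\alpha-1,\alpha$, and is $I(c)$ otherwise.

It remains to locate the sign changes of $\epsilon$. We have $\epsilon(1)=\operatorname{sign}\beta$, and the sign changes from $c$ to $c+1$ exactly when $c=\lfloor tm/|\beta|\rfloor$ for some $t\ge1$. For $0<t<2\nu$, the number $tm/|\beta|$ is at distance less than $1/2\nu$ from the non-integer $t\alpha/2\nu$, so its floor is $c_t$. For $t\ge2\nu$ its floor is at least $\alpha-1$. The lemma follows. ∎

Suppose $\nu\ge2$, and put $g=c_2=\lfloor\alpha/\nu\rfloor$. For odd $t\le2\nu-3$, the gap $c_{t+2}-c_t$ is $g$ if the residue of $t\alpha$ modulo $2\nu$ increases at that step, and $g+1$ if it decreases. These residues run through all the odd residues. Hence
$$\begin{aligned}&\text{the gap } g+1\text{ occurs unless }\alpha\equiv1\pmod{2\nu},\\&\text{the gap } g\text{ occurs unless }\alpha\equiv-1\pmod{2\nu}.\end{aligned}\tag{4}$$

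Call a nonzero vector of $\Lambda$ *short* if it lies in $(-m,m)^2$. Since $I(-1)=1$, there is exactly one short vector in the second quadrant. Write it as $w=(C-m,\,m-D)$. The points $P$ with $P,P+w\in S$ form the rectangle
$$R_w=(m-C,m)\times(0,D).$$
The only points of $\Gamma$ on its boundary are the corners $e_1$ and $P_0=(m-C,D)$, where $\psi=\alpha$ and $\psi=-1$. The number of short vectors in the first quadrant is $I(0)$.

A *fan* for a quadrant is a list of vectors of $\Gamma$ running across it from one of $\pm e_1,\pm e_2$ to the next, with both coordinates monotone, in which consecutive vectors form a basis of $\Gamma$.

**Lemma 4.5.** *Let $Z\in\Gamma\cap(-m,m)^2$ be a nonzero vector in a quadrant with a fan. Let $R$ be the open rectangle with opposite corners $0$ and $Z$.*

1. *If $R\cap\Gamma$ is empty, then $Z$ belongs to the fan.*
2. *Suppose $R\cap\Gamma$ has $k\ge1$ points and contains no two consecutive fan vectors. Then $Z=(k+1)P$ for a fan vector $P$ that is not the midpoint of its neighbors.*

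*Proof of Lemma 4.5.* Every point of $\Gamma$ in the quadrant is a sum of fan vectors. If $Z$ is written as a sum of two or more of them, each term lies in $R$. This proves the first statement.

In the second, $Z$ and all points of $R\cap\Gamma$ are sums of fan vectors lying in $R$. These vectors are consecutive by monotonicity, so there is only one, say $P$. Then $Z=(k+1)P$. If $2P$ were the sum of the neighbors of $P$, they too would lie in $R$. ∎

**Lemma 4.6.** *If $\beta<0$, the knot has type (R2) or (R3).*

*Proof of Lemma 4.6.* There is exactly one short vector $u=(m-A,m-B)$ in the first quadrant. Since $0<\det(u,w)<2m^2$, we have $\det(u,w)=m^2$, and $u,w$ is a basis of $\Lambda$.

The vectors $u\pm w$ are not short, so $E=m-A-C$ and $F=m-B-D$ are positive. The determinant equation becomes $EF=AB+CD$.

The points $P$ with $P,P+u\in S$ form the rectangle $R_u=(0,A)\times(0,B)$. At its corners $0$ and $(A,B)$, the map $\psi$ takes the values $0$ and $\alpha-1$. Every double residue comes from exactly one point of $R_u$ or $R_w$.

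*Step 1: an excluded difference.* Put $H=(C,m-A)\times(m,m+F)$. The difference set $H-S$ is the open box circumscribed about the parallelogram on $u$ and $w$, and so contains no point of $\Lambda$.

Thus $H$ and $S$ have disjoint images in $\mathbb R^2/\Lambda$. These images have areas $EF$ and $m^2-AB-CD$, which add up to $m^2$. The boundary of $H$ lies in translates of $\bar S$, and the residues of the corners of $S$ are not empty. So every empty residue is $\psi(P)$ for some $P\in H\cap\Gamma$.

Next,
$$(\bar R_w-\bar R_u)+(H-H)=(0,m+E)\times(D-m,m-B).$$
This is the open box circumscribed about the parallelogram on $u$ and $-w$, so it too misses $\Lambda$. We conclude:

($*$) *No difference of two empty residues equals $\psi(P)-\psi(P')$ with $P\in\bar R_u\cap\Gamma$ and $P'\in\bar R_w\cap\Gamma$.*

Suppose $\alpha\not\equiv\pm1\pmod{2\nu}$. By (4), both $g$ and $g+1$ are differences of empty residues. If the double residue $g$ comes from $R_u$, compare it with $\psi(P_0)=-1$. If it comes from $R_w$, compare it with $\psi(0)=0$. Either comparison contradicts ($*$).

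The substitution $q\mapsto-q'$ replaces $(\alpha,\beta)$ by $(-\beta,-\alpha)$. So we may assume $\alpha\equiv\beta\equiv1\pmod{2\nu}$, and write
$$\alpha=2\nu\ell+1,\qquad\beta=1-2\nu\ell',\qquad m=2\nu\ell\ell'+\ell'-\ell=\alpha\ell'-\ell.$$
Here $\ell\ge1$, $\ell'\ge2$ and $c_t=t\ell$.

If $\nu\ge2$, then $2\ell$ is a difference of empty residues. Starting from $0$, ($*$) shows inductively that all double residues come from $R_u$. If $\nu=1$ there are no double residues. In both cases $R_w\cap\Gamma$ is empty, and $\psi$ maps $\bar R_u\cap\Gamma$ bijectively onto $\{0,2\ell,\dots,2\nu\ell\}$.

*Step 2: the vector $u$.* Put $s=(V-U)/2\nu=(\ell',\ell)\in\Gamma$. The first quadrant has the fan
$$e_2,\ V,\ s,\ s-U,\ \dots,\ s-\ell U=e_1.$$
We check that no two consecutive vectors lie in $R_u$. Each point of $R_u\cap\Gamma$ has $\psi=2\ell i$ with $0<i<\nu$.

- If $V,s\in R_u$, then $e_2=\ell'V-s$ gives $2\ell j\equiv-1\pmod m$ for some $|j|\le\ell'(\nu-1)$.
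- If $P,P-U\in R_u$ are consecutive, then $e_1=P-yU$ with $1\le y\le\ell$. This gives $2\ell j\equiv\alpha$ for some $|j|\le\ell(\nu-1)$. Since $\ell\equiv\alpha\ell'$, we get $2\ell'j\equiv1\pmod m$.

In each case $m$ divides an odd integer of absolute value at most $2\ell\ell'(\nu-1)+1<m$, which is impossible.

Lemma 4.5 now gives $(A,B)=\nu P$ for a fan vector $P$, with $P\in\{V,s\}$ if $\nu\ge2$. Write $\psi(jP)=2\ell i_j$ with $0\le i_j\le\nu$. Since $m$ is odd and $2\nu\ell<m$, we have $i_{j+1}=i_j+i_1$. Hence $\psi(P)=2\ell$.

Suppose $P=V$, and note that $\Gamma\cap2\mathbb Z^2=2\Gamma$. If $\nu$ is odd, then $u=e_1+e_2-\nu V$ lies in $2\Gamma$, and $u/2$ is a second short vector in the first quadrant. If $\nu$ is even, then $(V+e_1+e_2)/2\in\Gamma\cap S$ maps to the empty residue $(\nu+1)\ell$. Both are impossible, so $P\ne V$.

*Step 3: the vector $w$.* We have $w=e_2-e_1-Z$ with $Z=(-C,D)$. The second quadrant has the fan
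$$-e_1,\ U,\ U+s,\ \dots,\ V-s,\ 2V-s,\ \dots,\ \ell'V-s=e_2.$$
By Lemma 4.5, either $Z=e_2-jV$ with $j\ge1$, or $Z=V-js$ with $2\le j\le2\nu$. We substitute these two options into $\det(u,w)=m^2$.

Let $\nu=1$. Then $u=e_2-iU$ with $i\ge1$. The second option gives $\beta=i(\beta+1)$, which fails by parity. The first gives $2ij=i+j$, so $i=j=1$ and $w=(1-m,\alpha)$. Thus $q\equiv\alpha(m+1)\pmod{m^2}$ with $\alpha\mid2m-1$. This is (R2).

Let $\nu\ge2$. Then $u=e_1+e_2-\nu s$. The first option gives $\ell=j(2\ell-1)$, so $\ell=1$. The second gives
$$(j-1)(\ell'-\ell)=\nu\big((2\ell-1)\ell'-3\ell+1\big).$$
If $\ell\ge2$, the last factor is positive and exceeds $3(\ell'-\ell)$, contradicting $j\le2\nu$.

So $\ell=1$ and $\alpha\ell'=m+1$. From $\ell'\psi(V)=\psi(e_2)+\psi(s)=1$ we get $\psi(V)=\alpha$. Thus $q\equiv\alpha(m+1)\pmod{m^2}$, which is (R3). ∎

**Lemma 4.7.** *If $\beta>0$, the knot has type (R2) or (R3).*

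*Proof of Lemma 4.7.* The only short vectors are $\pm w$, and $\psi$ maps $R_w\cap\Gamma$ bijectively onto the $c_t$ with $t$ odd. The substitution $q\mapsto q'$ exchanges the two coordinates, $\alpha$ with $\beta$, and $C$ with $D$.

*Step 1: $\alpha\equiv\beta\equiv1\pmod{2\nu}$.* Suppose not; then $\nu\ge2$. Since $2w$ is not short, we may assume by symmetry that $D<m/2$. By (4), two points of $R_w\cap\Gamma$ differ by a vector $\delta=(x,y)$ with $\psi(\delta)=g+1$. Here $0<|x|<C$ and $0<|y|<D$.

The residue $g$ is empty, so $P_0+\delta\notin S$. This forces $x<C-m$. If $y>0$, then $e_1+\delta\in R_w$. If $y<0$, then $e_1+\delta+P_0\in R_w$. So $\alpha+g+1$ or $\alpha+g$ is congruent to some $c_t$, and must equal $m+c_t$. It follows that $m-\alpha\le g\le\alpha/\nu$.

But $2\nu(m-\alpha)=\alpha(\beta-2\nu)-1$, and $\beta-2\nu$ is odd and positive. Hence $\beta=2\nu+1$, a contradiction.

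We may therefore write
$$\alpha=2\nu\ell+1,\qquad\beta=2\nu\ell'+1,\qquad m=2\nu\ell\ell'+\ell+\ell',$$
with $\ell,\ell'\ge1$.

*Step 2: the vector $w$.* Put $Z=(-C,D)$, $R=R_w-e_1$ and $s=(V-U)/2\nu=(-\ell',\ell)$. On the $\nu$ points of $R\cap\Gamma$, the map $\psi$ takes the values $-(t\ell+1)$ with $t$ odd and $0<t<2\nu$. Also $\psi(Z)=-(2\nu\ell+2)$. The second quadrant has the fan
$$-e_1=s-\ell U,\ \dots,\ s-U,\ s,\ s+V,\ \dots,\ s+\ell'V=e_2.$$

Suppose consecutive vectors $P$ and $P+V$ lie in $R$, with parameters $t$ and $t'$. We have $e_2=P+xV$ for some $1\le x\le\ell'$. Applying $\psi$ gives $m\mid\ell\,(t+x(t'-t))$. The second factor is odd and has absolute value less than $2\nu\ell'$, which is impossible. By symmetry, consecutive vectors $P$ and $P-U$ cannot both lie in $R$.

Lemma 4.5 gives $Z=(\nu+1)s$.

*Step 3: conclusion.* Let $\nu=1$, so that $\alpha\beta=2m+1$. Put $v=(m+1,\alpha)$. Then $v+w=(\beta,m+1)$ and $\det(v,w)=m^2$. Since $w$ is primitive in $\Lambda$, the half-open segment $[v,v+w)$ contains a point of $\Lambda$.

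Any such point other than $v$ lies in $(0,m]^2$ and is not $(m,m)$. It would be a short vector in the first quadrant, and there is none. So $v\in\Lambda$, and $-q\equiv\alpha(m-1)\pmod{m^2}$. This is (R2).

Let $\nu\ge2$. Both $s$ and $2s$ lie in $R$, so $m\mid(2t-t')\ell+1$ for some $0<t,t'<2\nu$. If $\ell'\ge2$, this integer is smaller than $m$ in absolute value, so it vanishes and $\ell=1$. By symmetry we may thus assume $\ell=1$. Then $m=\alpha\ell'+1$, and $\ell'\ge2$ because $m$ is odd.

Write $\psi(js)=-2i_j$ with $0\le i_j\le\nu+1$. Since $2\nu+2<m$, we have $i_{j+1}=i_j+i_1$. As $i_{\nu+1}=\nu+1$, this gives $\psi(s)=-2$. Then $\ell'\psi(V)=\psi(e_2)-\psi(s)=1$, so $\psi(V)=-\alpha$. Hence $-q\equiv\alpha(m-1)\pmod{m^2}$ with $\alpha\mid m-1$, which is (R3). ∎

This completes the proof of Proposition 4.3.

### 4.3 Embeddings in $S^4$

**Theorem 4.8.** *A connected sum of lens spaces embeds locally flatly in $S^4$ if and only if it has the form $Y\#-Y$, with $Y$ a connected sum of lens spaces of odd order. A connected sum of two-bridge knots is topologically doubly slice if and only if it has the form $J\#-J$.*

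*Proof of Theorem 4.8.* Sufficiency in both statements follows from Zeeman's twist spinning [Ze]. Necessity in the second follows from the first by taking double branched covers.

So suppose $\#_iL(p_i,q_i)$, with all $p_i>1$, separates $S^4$ into $W_1$ and $W_2$. The Mayer–Vietoris sequence shows that $\hat H=\bigoplus\hat H_i$ is the direct sum of the images of $\hat H(W_1)$ and $\hat H(W_2)$. Both images are isotropic.

All $p_i$ are odd, as in [KK]. Indeed, suppose the 2-part of $\hat H$ has exponent $2^a>1$. The splitting shows that the self-linking of each of its elements is killed by $2^{a-1}$. This fails for a generator of the 2-part of some $\hat H_i$.

Thus $W_1$ is a $\mathbb Z_2$-homology ball. Attaching 3-handles makes it a mod 2 punctured sphere whose subgroup $M$ is a direct summand of $\hat H$.

Let $b$ be a block from Theorem 3.2, with groups $M_b\subset\hat H_b$. Then $M_b$ is a direct summand of $\hat H_b$ and equals its own annihilator. So $\hat H_b\cong M_b\oplus M_b$. As $\hat H_b$ is a sum of at most two nontrivial cyclic groups, $b$ is a pair $\{i,j\}$, the group $M_b$ is cyclic, and $p_i=p_j$.

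The group $M_b$ induces an isomorphism $M_i^\perp/M_i\cong M_j^\perp/M_j$, so $|M_i|=|M_j|$. Since $M_i\oplus M_j\subset M_b$ is cyclic, $M_i=M_j=0$. By Theorems 3.2(b) and 2.2, the two lens spaces in the block are mirror images. ∎

### 4.4 Examples

**$K(15,7)$ and $K(15,4)$.** These knots have the same knot Floer homology, and are distinguished in [Gr] by that of their lifts. Neither is reducible or amphichiral, and they are distinct up to mirror image. So they generate a copy of $\mathbb Z^2$ in the topological concordance group. If $J$ is any knot topologically concordant to $a\,K(15,7)\,\#\,b\,K(15,4)$, then $H_1(\Sigma(J))$ contains $\mathbb Z_{15}^{|a|+|b|}$.

**$K(225,94)$.** Miller [Mi] used twisted Alexander polynomials to show that this knot is not topologically slice. Here $q\equiv q'\equiv4\pmod{15}$. For a reducible knot of determinant $225$, one of $q,q'$ is $\pm1$ or $\pm7$ modulo $15$. So the knot is not reducible. Since $94^2\equiv61\pmod{225}$, it has infinite topological concordance order. Every knot topologically concordant to it has determinant divisible by $225$.

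**Other knots.** Let $K_1,K_2,\dots$ be any knots whose double covers have only nondegenerate characters. Suppose their determinants are distinct and squarefree, and each has a prime factor congruent to $3$ modulo $4$. Then the $K_i$ are linearly independent in the topological concordance group.

To see this, apply Theorem 3.2 to a nontrivial relation. Squarefreeness gives $M_i=0$ for every summand. Each summand is then paired with another of the same determinant, hence with an identically oriented copy of itself. The pairing is an anti-isometry of a cyclic linking form. This would make $-1$ a square modulo the determinant, which it is not.
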